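# Local well-posedness of the two-dimensional periodic nonlinear Schrödinger equation with nonlinearity $\bar u^2$ and space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct local solutions to the nonlinear Schrödinger equation (NLS) with nonlinearity $\bar u^2$ on $\mathbb T^2$, driven by additive space-time white noise or started from spatial white noise. Slightly rougher noises are also allowed. At these regularities the deterministic problem is ill-posed and the probabilistic scaling is critical or supercritical. After a divergent mass renormalization, the regularized solutions converge to a limit that does not depend on the regularization. For white noise, the dispersion relation of the limit acquires a logarithmic correction.

## 1. Introduction

### 1.1. The quadratic NLS with white noise

We consider
$$
\begin{cases} i\partial_tu+\Delta u=\bar u^2+\sqrt{a_1}\,\langle\nabla\rangle^\alpha\xi,\\ u|_{t=0}=\phi+\sqrt{a_0}\,\langle\nabla\rangle^\alpha\eta\end{cases}\tag{1.1}
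$$
on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, where $a_0,a_1\ge0$ and $\phi\in L^2(\mathbb T^2)$. The spatial and space-time white noises are
$$\eta=\sum_n g_ne^{in\cdot x},\qquad \xi=\sum_n\dot\beta_n(t)e^{in\cdot x}.$$
Here the $g_n$ are standard complex Gaussians, the $\beta_n$ are complex Brownian motions with $\mathbb E|\beta_n(t)|^2=t$, and all are independent. The random part of the linear solution belongs to $H^s$ only for $s<-1-\alpha$. The main case is $\alpha=0$.

The deterministic theory in negative Sobolev spaces goes back to Kenig–Ponce–Vega [13]. On $\mathbb T^2$, Grünrock [8] proved local well-posedness for $s>-\frac12$, and Liu [16] reached $s>-\frac23$ with modified $X^{s,b}$-spaces. Kishimoto [15] proved norm inflation for $s\le-1$, where $-1$ is the scaling critical regularity. Thus no improvement of the deterministic theory in $H^s$ can reach white noise.

The random data theory was initiated by Bourgain [1]. Deng–Nahmod–Yue [3, 4] introduced the probabilistic scaling and treated the whole subcritical range for gauge-invariant odd powers. The closest work to ours is Liu [17], on quadratic nonlinearities on $\mathbb T^2$. In our normalization, he proved almost sure local well-posedness for $\alpha<-\frac12$ for the mean-free part of $|u|^2$. For $\bar u^2$, he suggested that higher order or paracontrolled expansions might go further, and he computed the critical exponent in Table 1.

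| Nonlinearity $\bar u^2$ on $\mathbb T^2$ | Range |
|---|---|
| Covered by deterministic well-posedness [16] | $\alpha<-\frac13$ |
| Critical for the probabilistic scaling [17] | $\alpha=0$ |
| Divergence of the second Picard iterate [17] | $\alpha\ge\frac12$ |
| **Local well-posedness (this paper)** | **$\alpha\le\alpha_0$, with $\alpha_0>0$** |

*Table 1. Gaussian data $\langle\nabla\rangle^\alpha\eta$.*

Rough additive forcing has been studied for the cubic NLS on $\mathbb T$ with almost space-time white noise [7], and for quadratic equations with fractional or spatially smoothed noise [5, 6, 18]. See also [22] for white noise data for the cubic NLS on $\mathbb T$. We know of no earlier local theory for an NLS in two dimensions with additive space-time white noise.

A *regularization* is a sequence of finitely supported functions $h_k:\mathbb Z^2\to[0,1]$ converging pointwise to $h_\infty=1$. Put
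$$\lambda_k(n)=h_k(n)\langle n\rangle^\alpha,\qquad \Phi(n,m)=1+|n|^2+|m|^2+|n+m|^2,$$
$$
c_k=4\sum_m\frac{\lambda_k(m)^2}{\Phi(0,m)},\qquad \rho_k(n)=4\sum_m\lambda_k(m)^2\Big(\frac1{\Phi(0,m)}-\frac1{\Phi(n,m)}\Big).\tag{1.2}
$$
For $\alpha\geq0$ we have $c_k\to\infty$, whereas $\rho_k(n)$ has a finite limit when $\alpha<\frac12$. Let $u^{(k)}$ be the maximal solution of
$$
\begin{cases} i\partial_tu+\Delta u=\bar u^2+(a_0+a_1t)\,c_k\,u+\sqrt{a_1}\,\lambda_k(D)\xi,\\ u|_{t=0}=\phi+\sqrt{a_0}\,\lambda_k(D)\eta.\end{cases}\tag{1.3}
$$
This is an $L^2$-solution in the usual sense, recalled in Subsection 4.2. For $k\in\mathbb N\cup\{\infty\}$, let $z^{(k)}$ solve
$$
i\partial_tz+\Delta z=(a_0+a_1t)\rho_k(D)z+\sqrt{a_1}\,\lambda_k(D)\xi,\qquad z|_{t=0}=\sqrt{a_0}\,\lambda_k(D)\eta.\tag{1.4}
$$

**Theorem 1.1.** *There is $\alpha_0>0$ with the following property. Let $\alpha\le\alpha_0$, $a_0,a_1\ge0$ and $\phi\in L^2(\mathbb T^2)$. There exist an almost surely positive random time $T$ and a random distribution*
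$$u\in z^{(\infty)}+C([0,T];H^{-1/20}(\mathbb T^2))$$
*such that, for every regularization, $u^{(k)}$ exists on $[0,T]$ with probability tending to one, and*
$$
\big\|(u^{(k)}-z^{(k)})-(u-z^{(\infty)})\big\|_{C([0,T];H^{-1/20})}\longrightarrow0\quad\text{in probability}.
$$
*In particular, $u^{(k)}\to u$ in probability in $C([0,T];H^s)$ for $s<\min(-1-\alpha,-\frac1{20})$. Neither $T$ nor $u$ depends on the regularization.*

For $\alpha=0$ and $h_k=\mathbf 1_{|n|\le k}$, one has
$$c_k=4\pi\log k+O(1),\qquad \rho_\infty(n)=4\pi\log\langle n\rangle+O(1).$$
So the solution with white noise data ($a_0=1$, $a_1=0$) equals
$$\sum_n g_ne^{in\cdot x-it(|n|^2+\rho_\infty(n))}$$
up to a remainder that is almost one derivative smoother.

### 1.2. Two interactions and the strategy

The following formal computations explain the proof.

**Example 1 (contraction).** Two free modes $z_m$ and $f_n$ force the mode $-(n+m)$, with amplitude about $-2\bar z_m\bar f_n/\Phi(n,m)$. A second interaction with $z_m$ returns the term $-4|z_m|^2f_n/\Phi(n,m)$ to the mode $n$. The expectation of the sum over $m$ diverges. The constant $c_k$ removes the divergence and leaves the unbounded multiplier $\rho_k$, which has to be built into $z$.

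**Example 2 (exchange).** Varying $|z_m|^2$ in the direction $f$ produces the operator
$$
(Af)_n(t)=-8z_n(t)\sum_{m\ne n}\frac{\operatorname{Re}(\bar z_m(t)f_m(t))}{\Phi(n,m)}.\tag{1.5}
$$
It gains no derivatives at $\alpha=0$ and loses derivatives for $\alpha>0$, so it cannot be treated perturbatively. However, in the interaction representation it is nilpotent up to a smoothing error.

We remove the part of $\bar u^2$ with large output modulation by a space-time normal form, cancel the contraction, and invert the linear operator containing $A$. Every remaining term gains regularity.

The normal form goes back to Shatah [19], and our ansatz is paracontrolled in the sense of [9, 10]. Our weights are those in the $L^2$-part of the modified norms of Kishimoto [14] and Liu [16]. Random operators are bounded by the tensor estimate of [4]. A linear correction of the frequencies is also used to pass the probabilistic scaling in [2], for the cubic NLS on the ball.

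**Remark 1.2.** By Theorem 1.1 and (1.3), the renormalized nonlinearity $(\bar u^{(k)})^2+(a_0+a_1t)c_ku^{(k)}$ converges in distributions on $\mathbb T^2\times(0,T)$. This is the sense in which $u$ solves (1.1). For $\alpha\ge0$ and $(a_0,a_1)\neq(0,0)$ the square alone diverges, since $c_k^{-1}(\bar u^{(k)})^2\to-(a_0+a_1t)u\ne0$.

**Remark 1.3.** The proof is unchanged if one adds the same convergent real sequence to $c_k$ and to $\rho_k$. Hence no counterterm is needed for $\alpha<0$. The constant $\alpha_0$ is small, and we do not determine its optimal value.

## 2. Notations and function spaces

### 2.1. Notations

Fix $\delta=\frac1{100}$ and a sufficiently small absolute constant $\varepsilon\ll\delta$, and set $\alpha_0=\varepsilon$. All estimates are uniform in $k\in\mathbb N\cup\{\infty\}$, and we usually omit $k$.

We take time to be periodic, $t\in\mathbb T=[-\pi,\pi)$. We write $f_n(t)$ for spatial Fourier coefficients and $f_p$ for space-time Fourier coefficients, where $p=(n,\tau)\in\mathbb Z^3$. Set
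$$\mathcal L=i\partial_t+\Delta,\qquad \sigma=\sigma(p)=\tau+|n|^2,\qquad [p]=(1+|n|^2+|\tau|)^{1/2}.$$
Then $(\mathcal Lf)_p=-\sigma f_p$. We also label $p$ by $(n,\sigma)$, and use $n_j,\sigma_j$ for $p_j$ and $n',\sigma'$ for $p'$. For dyadic $L$, $Q_L$ is the projection onto $L\le\langle\sigma\rangle<2L$.

A tuple of frequencies has *scale* $R$, a dyadic number, if $R\le\max[p_j]<2R$. A subscript $R$ on a multilinear expression restricts its frequencies to scale $R$. Bounded values of $R$ are harmless in every estimate, so we assume that $R$ is large.

If $p_0+p_1+p_2=0$, then $\sum\sigma_j=\sum|n_j|^2$. Since $\langle\sigma\rangle\lesssim[p]^2\lesssim\langle n\rangle^2+\langle\sigma\rangle$, such a triple of scale $R$ satisfies
$$\max_j\langle\sigma_j\rangle\ge c_*R^2\tag{2.1}$$
for an absolute constant $c_*>0$. We call a frequency *high* if $\langle\sigma\rangle\ge c_*R^2$. We write $L\ll R^2$ if $2L\le c_*R^2$, and $L\sim R^2$ otherwise.

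For a deterministic or random quantity at scale $R$, the notation $X\lessapprox Y$ means
$$\|X\|_{L^r(\Omega)}\le C_rR^{C\varepsilon}Y\quad\text{for all }r<\infty,$$
with $C$ absolute. Such bounds can be multiplied, and they are preserved under maxima over $R^{O(1)}$ parameters. By Bernstein's inequality, they are also preserved under suprema in $(x,t)$ of trigonometric polynomials with frequencies $[p]\lesssim R$.

**Lemma 2.1.** *Fix $m\in\mathbb Z^2$ and $j\in\mathbb Z$, and consider pairs with $|n_1|,|n_2|\lesssim R$.*

(i) *There are $\lessapprox1$ solutions of $n_1+n_2=m$, $|n_1|^2+|n_2|^2=j$.*

(ii) *If $m\ne0$, there are $\lesssim R$ solutions of $n_1-n_2=m$, $|n_1|^2-|n_2|^2=j$.*

*Proof.* In (i), $|n_1-n_2|^2=2j-|m|^2$, and the divisor bound in $\mathbb Z[i]$ applies. In (ii), $n_1$ lies on a line. ∎

### 2.2. Function spaces

Let
$$\|f\|_{X^{s,b}}=\|\langle n\rangle^s\langle\sigma\rangle^bf_p\|_{\ell^2},\qquad \|f\|_{W^{s,b}}=\|[p]^s\langle\sigma\rangle^bf_p\|_{\ell^2}.$$
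We use
$$
\mathcal V=W^{-5\delta,\frac12-\delta},\quad \mathcal W=W^{-5\delta,\frac12+3\delta},\quad \mathcal F=W^{-4\delta,-\frac12+3\delta},\quad \mathcal C=C(\mathbb T;H^{-\delta}).
$$
From $\langle n\rangle\le[p]\lesssim\langle n\rangle\langle\sigma\rangle^{1/2}$ and Cauchy–Schwarz, we get
$$
\mathcal W\subset\mathcal V\subset X^{-5\delta,\frac12-4\delta},\qquad L^2_tH^{-4\delta}\subset\mathcal F,\qquad W^{s,\frac12+3\delta}\subset C(\mathbb T;H^s)\quad(-5\delta\le s\le0).\tag{2.2}
$$

Operators are real-linear. We write $|||G|||$ for the norm of $G:X^{0,\frac12}\to X^{0,-\frac12}$. If $f$, and the input and output of $G$, have frequencies $[p]\lesssim R$, then
$$
\begin{gathered}\|f\|_{X^{0,\frac12}}\lesssim R^{7\delta}\|f\|_{\mathcal V},\qquad \|G\|_{\mathcal V\to\mathcal F}\lesssim R^{13\delta}|||G|||,\\ |||G|||\lesssim R^\varepsilon\max_{L,L'}\,(LL')^{-\frac12}\|Q_LGQ_{L'}\|_{L^2\to L^2}.\end{gathered}\tag{2.3}
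$$

The next estimate is of the type proved in [8].

**Lemma 2.2.** *We have $\|\bar f\bar g\|_{X^{\frac12,-\frac12+4\delta}}\lesssim\|f\|_{X^{-5\delta,\frac12-4\delta}}\|g\|_{X^{-5\delta,\frac12-4\delta}}$, and the convolution defining $\bar f\bar g$ converges absolutely. In particular, $(f,g)\mapsto\bar f\bar g$ maps $\mathcal V\times\mathcal V$ to $\mathcal F$.*

*Proof.* Consider the dual trilinear form at scale $R$, with absolute values and with modulations $L_0\ge L_1\ge L_2$. By (2.1), $L_0\sim R^2$. For fixed $p_0$, Lemma 2.1(i) leaves $\lessapprox L_1L_2$ choices of $(p_1,p_2)$. By Cauchy–Schwarz, the form is therefore $\lessapprox R^{-1}$ times the product of the three $X^{0,\frac12}$-norms. Passing to the stated norms costs $R^{\frac12+34\delta}$, so the sum over $R$ converges. ∎

### 2.3. The Gaussian field

Fix a smooth real cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
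$$\theta(t)=\chi(t)^2(a_0+a_1t_+),\qquad \omega_n(t)=t|n|^2+\rho(n)\int_0^t\theta.$$
Define $z_n=e^{-i\omega_n}x_n$, where
$$
x_n(t)=\lambda(n)\chi(t)\Big(\sqrt{a_0}\,g_n-i\sqrt{a_1}\int_0^{t_+}e^{i\omega_n}\,d\beta_n\Big).\tag{2.4}
$$
This field solves (1.4) on $[0,1]$ and extends periodically in time. Its spatial modes are independent circular Gaussian processes. We have $\mathbb E|z_n(t)|^2=\lambda(n)^2\theta(t)$, and $\mathbb E[\bar x_n(t)x_n(t')]$ is real.

The bracket in (1.2) is $O(\langle m\rangle^{-2}\min(1,\langle n\rangle/\langle m\rangle))$. Hence $|\rho(n)|\lesssim\langle n\rangle^{2\varepsilon}$ and $\rho_k\to\rho_\infty$ pointwise. By Doob's inequality, each $x_n$ and $z_n$ converges in $L^r(\Omega;C_t)$ as $k\to\infty$, with norm $\lesssim\langle n\rangle^\alpha$.

Colons denote Wick products, and $z^\pm$ stands for $z$ or $\bar z$.

**Lemma 2.3.** *Let $\mu(p)=C\langle n\rangle^{3\varepsilon}\langle\sigma\rangle^{-1}$ with $C$ large. The covariance matrix of $(z_p)$ is at most $\operatorname{diag}(\mu^2)$. Consequently, for deterministic $K$ and $r<\infty$,*
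$$
\Big\|\sum K(p_1,\dots,p_j):\!z^\pm_{p_1}\cdots z^\pm_{p_j}\!:\Big\|_{L^r(\Omega)}^2\lesssim_{j,r}\sum|K|^2\mu(p_1)^2\cdots\mu(p_j)^2.\tag{2.5}
$$

*Proof.* Fix $n$, and let $f(t)=\sum_\sigma b_\sigma e^{-i\sigma t}$ and $G=\chi e^{-i\rho(n)\int_0^t\theta}$. By (2.4) and the Itô isometry,
$$
\mathbb E\Big|\sum_\sigma b_\sigma z_{n,\sigma}\Big|^2\lesssim\lambda(n)^2\sup_{t'}\Big|\int_{t'}^\pi fG\,dt\Big|^2\cdot a_0\Big|_{t'=-\pi}+a_1\lambda(n)^2\int_0^\pi\Big|\int_{t'}^\pi fG\,dt\Big|^2dt',
$$
where the first term is evaluated at $t'=-\pi$ only. Write $f=b_0+F'$ with $|b_0|+\|F\|_{L^2}\lesssim\|f\|_{H^{-1}}$, and integrate by parts. The right side is then $\lesssim\lambda(n)^2(1+|\rho(n)|)^2\|f\|_{H^{-1}}^2$. Independence in $n$ gives the first claim. The Wiener–Itô isometry and hypercontractivity [11] give (2.5). ∎

We also need a form of the random tensor estimate of [4]. The proof through the noncommutative Khintchine inequality is due to Bringmann and Kaneshiro; see [12].

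**Lemma 2.4.** *Let $j\in\{1,2\}$, and let $K(y,y',p_1,\dots,p_j)$ be deterministic, with all indices in sets of size $R^{O(1)}$. Put $h=K\prod_i\mu(p_i)$. A* flattening *of $h$ is a matrix whose rows are indexed by $y$ and some of the $p_i$, and whose columns are indexed by $y'$ and the remaining $p_i$. Then the matrix*
$$G_{yy'}=\sum K:\!z^\pm_{p_1}\cdots z^\pm_{p_j}\!:$$
*satisfies $\|G\|\lessapprox$ the largest operator norm of a flattening of $h$.*

*Proof.* For matrices $M_l$ of size at most $d$ and independent standard Gaussians $\gamma_l$, the noncommutative Khintchine inequality states
$$
\Big\|\,\big\|\textstyle\sum\gamma_lM_l\big\|\,\Big\|_{L^r(\Omega)}\lesssim_r\sqrt{\log 2d}\;\max\big(\|\textstyle\sum M_lM_l^*\|,\|\sum M_l^*M_l\|\big)^{1/2};
$$
see [21, Theorem 4.1.1]. By Lemma 2.3, $z_p=\mu(p)\sum_lU_{pl}\gamma_l$ with $\|U\|\le1$, and applying $U$ to one index does not increase flattening norms. This proves the case $j=1$.

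For $j=2$, write $G=Q(z,z)-\mathbb EQ(z,z)$ with $Q$ symmetric and real-bilinear. Let $\tilde z$ be an independent copy of $z$. By Jensen's inequality, the moments of $\|G\|$ are bounded by those of $\|Q(z+\tilde z,z-\tilde z)\|$, which has the law of $2\|Q(z,\tilde z)\|$. Now apply the case $j=1$ twice. ∎

In our applications, a frequency constraint makes each flattening block diagonal. We bound its norm by the largest Hilbert–Schmidt norm of a block.

### 2.4. The normal form

Define
$$
\mathcal B(f,g)_p=-\frac1{\sigma(p)}\sum_{\substack{p+p_1+p_2=0\\|\sigma(p)|>\max([p],[p_1],[p_2])}}\bar f_{p_1}\bar g_{p_2},\qquad \mathcal R(f,g)=\bar f\bar g-\mathcal L\mathcal B(f,g).
$$
At scale $R$, the output of $\mathcal B$ has $|\sigma|>R$ and the output of $\mathcal R$ has $|\sigma|<2R$. Set
$$
Y=\mathcal B(z,z),\qquad B=2\mathcal B(z,\cdot),\qquad S=2\mathcal R(z,\cdot),\qquad \Gamma=\theta(t)\big(c_k-\rho(D)\big).
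$$
With $A$ as in (1.5), define
$$
Hf=SBf+\Gamma f+2\bar Y\bar f-Af,\qquad f_*=\mathcal R(z,z)+(SY+\Gamma z)+(SBY+\Gamma Y)+\bar Y^2.\tag{2.6}
$$

For finite $k$, the field $z$ has finitely many spatial modes, and $(z_p)\in\ell^{4/3}$ almost surely. By Young's inequality, all sums defining the Fourier coefficients in (2.6) converge absolutely for $f\in\mathcal V$, so they may be rearranged. For $k=\infty$, the objects are defined by the rearranged series of the next section.

## 3. Multilinear estimates

**Proposition 3.1.** *The following objects are almost surely finite in the stated spaces for all $k\in\mathbb N\cup\{\infty\}$. As $k\to\infty$, they converge there in probability to their values at $k=\infty$.*

(i) *The sequence $(B_R)_R$, absolutely summable in the norm of operators $\mathcal V\to\mathcal V\cap\mathcal C$, and the operator $S:\mathcal W\to\mathcal F$.*

(ii) *The operator $H:\mathcal V\to\mathcal F$.*

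(iii) *The fields $Y\in\mathcal C$, $BY\in\mathcal V\cap\mathcal C$ and $f_*\in\mathcal F$.*

We write each object as a series whose terms involve finitely many $z_p$ and their covariances, and we prove summable bounds uniform in $k$. Each term converges as $k\to\infty$. The convergence statements therefore follow by dominated convergence, and only the bounds need proof.

### 3.1. First order operators and the field $Y$

**Lemma 3.2.** *Let $(Zf)_p=\sum K\bar z_{p_1}\bar f_{p'}$, summed over $p+p_1+p'=0$ at scale $R$, where $|K|\lesssim1$ is deterministic. Then*
$$\|Q_LZQ_{L'}\|_{L^2\to L^2}\lessapprox\max(L,L')^{1/2}.$$
*If $L,L'\ll R^2$, the bound holds with an additional factor $R^{-1}$.*

*Proof.* Apply Lemma 2.4. The flattening with rows $p$ has one row in each block. Once $p,\sigma_1,\sigma'$ are fixed, Lemma 2.1(i) leaves $\lessapprox1$ choices of $(n_1,n')$. The squared norm of the row is thus $\lessapprox L'\sum_{\sigma_1}\langle\sigma_1\rangle^{-2}$. The other flattening is symmetric. If $L,L'\ll R^2$, then $p_1$ is high by (2.1), and the sum over $\sigma_1$ is $O(R^{-2})$. ∎

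The restrictions on the output modulations of $S$ and $B$ now give
$$
\begin{gathered}|||S_R|||+|||\mathcal LB_R|||\lessapprox1,\\ |||S_RQ_L|||\lessapprox R^{-1}\quad\text{and}\quad |||Q_L\mathcal LB_R|||\lessapprox R^{-\frac12}\qquad\text{if }L\ll R^2.\end{gathered}\tag{3.1}
$$

*Proof of Proposition 3.1(i).* For $S_RQ_{L'}$ with $L'\ll R^2$, use (3.1) and (2.3). If $L'\sim R^2$, then $\|Q_{L'}f\|_{L^2}\lesssim R^{-1-\delta}\|f\|_{\mathcal W}$ for $f$ with frequencies $[p']\lesssim R$. Lemma 3.2 and $L^2\subset\mathcal F$ then give $\|S_R\|_{\mathcal W\to\mathcal F}\lessapprox R^{-\delta}$.

Next consider $Q_LB_R$. If $L\ll R^2$, its norm on $X^{0,\frac12}$ is $\lessapprox R^{-1/2}$ by (3.1). By (2.3) and Cauchy–Schwarz in $\sigma$, its norm from $\mathcal V$ to $\mathcal V\cap\mathcal C$ is $\lessapprox R^{-1/2+7\delta}$.

If $L\sim R^2$, Lemma 3.2 gives $\|Q_LB_R\|_{L^2\to L^2}\lessapprox R^{-1}$. Hence
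$$\|Q_LB_R\|_{\mathcal V\to\mathcal V}\lessapprox R^{1-7\delta}R^{-1}R^{5\delta}=R^{-2\delta}.$$
For the $\mathcal C$-norm, fix $t$ and apply Lemma 2.4 to $f\mapsto(Q_LB_RQ_{L'}f)(t)$, with $y=n$ and $y'=p'$. The kernel is $O(R^{-2})$ and is supported on $n+n_1+n'=0$. The blocks of the two flattenings are indexed by $n$ and by $n'$, respectively. Each has squared Hilbert–Schmidt norm $\lessapprox R^{-4}R^2L'$. Taking the supremum in $t$, we obtain $\|Q_LB_R\|_{X^{0,1/2}\to C_tL^2}\lessapprox R^{-1}$, which suffices by (2.3). ∎

Let
$$m_{2,R}(p)=\sum\mu(p_1)^2\mu(p_2)^2,$$
summed over $p+p_1+p_2=0$ at scale $R$. As in Lemma 3.2,
$$m_{2,R}(p)\lessapprox1,\qquad m_{2,R}(p)\lessapprox R^{-2}\quad\text{if $p$ is not high}.\tag{3.2}$$
Therefore $\nu_R=\mathbf 1_{|\sigma|>R}\,\sigma^{-2}m_{2,R}$ satisfies $\nu_R\lessapprox R^{-4}$, and
$$\mathbb E|Y_p|^2\lesssim\nu(p):=\sum_R\nu_R(p)\lesssim[p]^{-4+C\varepsilon}.\tag{3.3}$$
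For fixed $n$, the sum of $\nu_R$ over $\langle\sigma\rangle\sim L$ is $\lessapprox R^{-2}$, and it is $\lessapprox R^{-3}$ if $L\ll R^2$. Applying (2.5) at fixed $t$, or at fixed $(x,t)$, and then taking suprema, we get
$$
\|Y_R\|_{\mathcal C}\lessapprox R^{-\delta},\qquad \|Q_LY_R\|_{L^\infty}\lessapprox\begin{cases}1&\text{if }L\sim R^2,\\R^{-1/2}&\text{if }L\ll R^2.\end{cases}\tag{3.4}
$$
In particular, $Y\in\mathcal C$.

### 3.2. Second order operators

The definitions give
$$
(SBf)_p=-4\sum_{p+p_1=p_2+p'}\frac{\mathbf 1_1}{\sigma(q)}\,\bar z_{p_1}z_{p_2}f_{p'},\qquad q=-p-p_1,\tag{3.5}
$$
$$
(2\bar Y\bar f)_p=-2\sum_{p+p'=p_1+p_2}\frac{\mathbf 1_2}{\sigma(q)}\,z_{p_1}z_{p_2}\bar f_{p'},\qquad q=-p-p'.\tag{3.6}
$$
Here $\mathbf 1_1$ imposes $|\sigma(q)|>\max([q],[p_2],[p'])$ and $|\sigma(p)|\le\max([p],[p_1],[q])$, while $\mathbf 1_2$ imposes $|\sigma(q)|>\max([q],[p_1],[p_2])$.

In this subsection, $R$ is the scale of $(p,p',p_1,p_2,q)$, and $L_q$ is the dyadic size of $\langle\sigma(q)\rangle$. We call a tuple

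- *principal* if $L_q\sim R^2$;
- a *contraction* if it occurs in (3.5) and $n_1=n_2$, so that $n'=n$;
- an *exchange* if $n\ne n'$ and $\{n_1,n_2\}=\{n,n'\}$.

**Lemma 3.3.** *Let $G$ be the Wick-ordered part of (3.5) or (3.6) at scale $R$, with the principal exchanges removed. Then $|||G|||\lessapprox R^{-1/2}$.*

*Proof.* **Case 1: principal tuples.** The kernel is $O(R^{-2})$. We apply Lemma 2.4 to $Q_LGQ_{L'}$.

Consider the flattening with rows $p$. Fix $p$ and the three other modulations. Choose the spatial frequency on the same side of the constraint as $n$, in $O(R^2)$ ways. Lemma 2.1(i) then leaves $\lessapprox1$ choices for the other two. The norm is thus $\lessapprox R^{-1}(L')^{1/2}$. The flattening with columns $p'$ is symmetric.

In the remaining flattenings, the rows are $(p,p_i)$ and the columns are $(p',p_j)$. A block fixes the sum or the difference of each pair. If it fixes the sum, or a difference with nonzero spatial part, Lemma 2.1 bounds its squared Hilbert–Schmidt norm by
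$$\lessapprox R^{-4}(RL)(RL').$$
If the spatial difference vanishes, then $n=n_i$ and $n'=n_j$. As exchanges are excluded, $n=n'$. The block then splits further according to $n$, and the bound is $\lessapprox R^{-4}LL'$. By (2.3), the principal tuples contribute $\lessapprox R^{-1}$.

**Case 2: $L_q\ll R^2$ in (3.5).** Before Wick ordering, this part is a sum of operators $S_{R_1}Q_{L_q}B_{R_2}$ with $\max(R_1,R_2)=R$. By (3.1), the factor at scale $R$ gains $R^{-1/2}$ and the other is $\lessapprox1$. The expectation obeys the same bound by Jensen's inequality.

**Case 3: $L_q\ll R^2$ in (3.6).** No Wick correction is needed here. Up to conjugation and frequency projections, the operator is a sum of multiplications by $Q_{L_q}Y_{R_2}$ with $R_2\le R$. If $R_2=R$, then (3.4) gives $R^{-1/2}$. If $R_2<R$, the triple $(p,p',q)$ has scale $R$, so $p$ or $p'$ is high. Then (3.4) and (2.3) give $R^{-1}$. ∎

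It remains to treat contractions and principal exchanges. Put
$$
\kappa_R(\sigma,\sigma')=\frac1{\langle\sigma-\sigma'\rangle}\min\Big(1,\frac{\langle\sigma\rangle+\langle\sigma'\rangle}R\Big),\qquad D=\mathbb E[SB]+\Gamma,\qquad D'=\mathcal L\,\mathbb E[B^2].
$$
Let $E$ be the sum of the principal exchange parts of (3.5) and (3.6), minus $A$.

**Lemma 3.4.** *The operators $D$ and $D'$ are diagonal in $n$. Their scale $R$ parts have kernels $\lessapprox\kappa_R(\sigma,\sigma')$. Moreover,*
$$|||D_R|||+|||E_R|||\lessapprox R^{-1/2}.$$

*Proof.* Write $m=n_1$ for a contraction and $m=n'$ for an exchange. Let
$$\Lambda=\langle\sigma\rangle+\langle\sigma'\rangle+\langle\sigma_1\rangle+\langle\sigma_2\rangle.$$
In both cases $q$ has spatial part $-(n+m)$. Thus $\sigma(q)$ equals $\Phi(n,m)-1-\sigma_2-\sigma'$ in (3.5), and $\Phi(n,m)-1-\sigma_1-\sigma_2$ in (3.6).

Suppose that $\Lambda\le cR$ for a small constant $c$. One of the two triples containing $q$ has scale $R$, so $q$ is high by (2.1). The tuple is then principal, the indicator equals $1$, and
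$$|\sigma(q)^{-1}-\Phi(n,m)^{-1}|\lesssim\Lambda R^{-4}.\tag{3.7}$$

We also use the following bound, in which $|\sigma_1|,|\sigma_2|\lesssim R^2$:
$$
\sum_{\sigma_2-\sigma_1=\sigma-\sigma'}\frac{\min(1,\Lambda/R)}{\langle\sigma_1\rangle\langle\sigma_2\rangle}\lessapprox\kappa_R(\sigma,\sigma').\tag{3.8}
$$
Indeed, without the minimum the sum is $\lessapprox\langle\sigma-\sigma'\rangle^{-1}$. The part $\langle\sigma_1\rangle+\langle\sigma_2\rangle$ of $\Lambda$ contributes $\lessapprox R^{-1}$, and $\langle\sigma-\sigma'\rangle\lesssim\langle\sigma\rangle+\langle\sigma'\rangle$.

**Contractions.** Let $C_m(\sigma_1,\sigma_2)=\mathbb E[\bar z_{m,\sigma_1}z_{m,\sigma_2}]$. The sum of $C_m$ over $\sigma_2-\sigma_1=j$ is the $j$-th Fourier coefficient of $\lambda(m)^2\theta$. Since $c_k-\rho(n)=4\sum_m\lambda(m)^2/\Phi(n,m)$, the kernel of $D$ is
$$
4\sum_{\sigma_2-\sigma_1=\sigma-\sigma'}\ \sum_mC_m(\sigma_1,\sigma_2)\Big(\frac1{\Phi(n,m)}-\frac{\mathbf 1_1}{\sigma(q)}\Big).
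$$
We define $D_R$ by restricting this sum to scale $R$.

The sum over $m$ of the absolute value of the bracket is $\lessapprox\min(1,\Lambda/R)$. For $\Lambda\le cR$, this follows from (3.7). Otherwise it follows from Lemma 2.1(i), which shows that $\Phi(n,\cdot)$ takes each value $\lessapprox1$ times. As $|C_m|\lessapprox\langle\sigma_1\rangle^{-1}\langle\sigma_2\rangle^{-1}$, (3.8) gives the kernel bound for $D_R$.

The kernel of $D'$ has no term $1/\Phi$, and the condition on $\sigma(p)$ is reversed. Its terms vanish when $\Lambda\le cR$, so the same proof applies.

**Exchanges.** Formula (3.5) contributes $\bar z_mz_nf_m$, and (3.6) contributes $z_nz_m\bar f_m$ twice. Replacing $\mathbf 1_j\mathbf 1_{\rm principal}/\sigma(q)$ by $1/\Phi(n,m)$ in these terms gives exactly $Af$. So $E$ is given by the same sums with the difference of the two symbols, and $E_R$ is their restriction to scale $R$.

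For fixed modulations, this difference is a matrix in $(n,m)$ with Hilbert–Schmidt norm $\lessapprox\min(1,\Lambda/R)$. This follows from (3.7) when $\Lambda\le cR$, and otherwise from
$$\sum_{|n|,|m|\lesssim R}\big(R^{-4}+\Phi(n,m)^{-2}\big)\lessapprox1.$$
Also $\sup_{[p]\lesssim R}\langle\sigma\rangle|z_p|\lessapprox1$. By (3.8), the $(\sigma,\sigma')$ entry of $E_R$ has norm at most $\kappa_R(\sigma,\sigma')+\kappa_R(\sigma,-\sigma')$ times a random factor $\lessapprox1$.

Schur's test now gives, for $G=D_R$ or $E_R$,
$$(LL')^{-1/2}\|Q_LGQ_{L'}\|_{L^2\to L^2}\lessapprox(LL')^{-1/2}\min\Big(1,\frac{L+L'}R\Big)\lesssim R^{-1/2}.\qquad∎$$

*Proof of Proposition 3.1(ii).* The operator $H$ is the sum over $R$ of $D_R$, $E_R$ and the two operators in Lemma 3.3. By (2.3), each has norm $\lessapprox R^{-1/2+13\delta}$ from $\mathcal V$ to $\mathcal F$. ∎

### 3.3. The source terms

*Proof of Proposition 3.1(iii).* We have already treated $Y$. By circularity, only a factor $z$ and a factor $\bar z$ can be paired. Thus $\mathcal R(z,z)$ and $\bar Y^2$ are Wick ordered, and Wick's formula gives
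$$
\begin{aligned}BY&=\,:\!BY\!:+\,\mathbb E[B^2]z,\\ SY+\Gamma z&=\,:\!SY\!:+\,Dz,\\ SBY+\Gamma Y&=\,:\!SBY\!:+\,DY+S\big(\mathbb E[B^2]z\big).\end{aligned}
$$

We use the following criterion, obtained by summing $\langle n\rangle^{-8\delta}$ over $|n|\lesssim R$. If $F$ has frequencies $[p]\lesssim R$, then
$$
\sup_n\sum_\tau\langle\sigma\rangle^{-1+6\delta}\,\mathbb E|F_p|^2\lessapprox R^{-2+6\delta}\quad\Longrightarrow\quad\mathbb E\|F\|_{\mathcal F}^2\lessapprox R^{-2\delta}.\tag{3.9}
$$

**Terms containing a contraction.** For $f=z$ or $f=Y$, Lemma 2.3 and (3.3) give $\|f_p\|_{L^2(\Omega)}\lessapprox\langle\sigma\rangle^{-1}$ on $[p]\lesssim R$. By Lemma 3.4, the coefficients of $D_Rf$ and $D_R'f$ have $L^2(\Omega)$-norm
$$
\lessapprox\sum_{|\sigma'|\lesssim R^2}\kappa_R(\sigma,\sigma')\langle\sigma'\rangle^{-1}\lessapprox\min(\langle\sigma\rangle^{-1},R^{-1}).
$$
By (3.9), $Dz$, $DY$ and $D'z$ belong to $\mathcal F$.

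The field $\mathbb E[B^2]z$ is supported in $|\sigma|>1$ and is obtained by dividing $D'z$ by $-\sigma$. So it belongs to $\mathcal W$, and $S(\mathbb E[B^2]z)\in\mathcal F$ by part (i). For each $n$, its scale $R$ part has $L^2(\Omega;\ell^1_\tau)$-norm $\lessapprox R^{-1}$. Hence it also belongs to $\mathcal C$.

**Wick-ordered terms.** We apply (2.5). The term $\mathcal R(z,z)$ is covered by (3.2) and (3.9), since its output has $|\sigma|<2R$.

There are $O(R^4)$ frequencies with $[p]\lesssim R$. So (3.3) gives $\nu*\nu(p)\lesssim[p]^{-4+C\varepsilon}$, and therefore $\bar Y^2\in\mathcal F$.

For the cubic terms, let
$$m_{3,R}(p)=\sum\mu(p_1)^2\nu(q),$$
summed over $p+p_1+q=0$ at scale $R$. We claim that, for every $n$,
$$\sum_{\tau:\langle\sigma\rangle\sim L}m_{3,R}(p)\lessapprox LR^{-2}.\tag{3.10}$$
Note that $\sum_{[q]\lesssim R}\nu(q)\lessapprox1$. If $L\sim R^2$, we sum over $q$ and $\sigma_1$, which together with $n$ determine all the frequencies, and obtain $\lessapprox1$. If $L\ll R^2$, then $q$ or $p_1$ is high. In the first case, $\nu(q)\lessapprox R^{-4}$ and $\sum\mu(p_1)^2\lessapprox R^2$. In the second case, $\mu(p_1)^2\lessapprox R^{-4}$ and $\sum\nu(q)\lessapprox1$. Thus $m_{3,R}(p)\lessapprox R^{-2}$, which proves (3.10).

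By (3.10) and (3.9), $:\!SY\!:\,\in\mathcal F$. The variances of the scale $R$ part of $:\!BY\!:$ are bounded by $\nu'_R=\mathbf 1_{|\sigma|>R}\,\sigma^{-2}m_{3,R}$, and
$$\sup_n\sum_\tau\langle\sigma\rangle\nu_R'(p)\lessapprox R^{-2}.\tag{3.11}$$
Summing in $n$, we see that this part has mean square $\lessapprox R^{-10\delta}$ in $\mathcal V$. By Cauchy–Schwarz in $\tau$, it has mean square $\lessapprox R^{-2\delta}$ in $\mathcal C$.

Finally, let $\nu'=\sum_R\nu'_R$. By (3.11), $\sum_{[q]\lesssim R}\langle\sigma(q)\rangle\nu'(q)\lessapprox1$. Consider the part of $:\!SBY\!:$ in which the triple $(p,p_1,q)$ of the outer operator $S$ has scale $R$. For fixed $n$, the sum of its variances over $\tau$ is
$$\lessapprox\sum_{q,\sigma_1}\nu'(q)\langle\sigma_1\rangle^{-2}\lessapprox R^{-2},$$
because $q$ or $p_1$ is high. Now (3.9) completes the proof. ∎

## 4. Local well-posedness

### 4.1. The linear estimate

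Let $\mathcal F'=W^{-\frac92\delta,-\frac12+3\delta}\supset\mathcal F$.

**Lemma 4.1.** *Almost surely there is a bounded operator $\mathcal G:H^{-\delta}\times\mathcal F'\to\mathcal W$ such that $w=\mathcal G(\psi,F)$ solves*
$$(\mathcal L-\theta\rho(D)-A)w=F\quad\text{on }(-1,1),\qquad w(0)=\psi.$$
*As $k\to\infty$, the operators $\mathcal G$ and $\theta\rho(D),A:\mathcal C\to\mathcal F$ converge in probability in operator norm.*

*Proof.* Under the substitution $w_n=e^{-i\omega_n}f_n$, the homogeneous equation becomes $\partial_tf=M(t)f$, where
$$(M(t)f)_n=8i\,x_n(t)\sum_{m\ne n}\frac{\operatorname{Re}(\bar x_m(t)f_m)}{\Phi(n,m)}.$$
Consider a block with output frequencies $\langle n\rangle\sim N_1$ and input frequencies of size $N_2$. Put $R=\max(N_1,N_2)$ and $N=\min(N_1,N_2)$.

Since $\Phi(n,m)\gtrsim\langle n\rangle^2+\langle m\rangle^2$, the supremum in $t$ of the Hilbert–Schmidt norm of this block of $M(t)$ is $\lessapprox N/R$. Hence $M(t)$ and $A(t)$ map $H^r$ to $H^{r-C\varepsilon}$ for $|r|\le\frac12$, uniformly in $t$, with summable block norms. Together with (2.2), this gives the bounds from $\mathcal C$ to $\mathcal F$.

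The composition of two factors is better. We have
$$
(M(t)M(t')f)_n=64i\,x_n(t)\sum_l\Xi_{nl}\operatorname{Re}(\bar x_l(t')f_l),\qquad \Xi_{nl}=\sum_{m\ne n,l}\frac{\operatorname{Re}\big(i\bar x_m(t)x_m(t')\big)}{\Phi(n,m)\Phi(m,l)}.
$$
The terms of $\Xi_{nl}$ are independent. They have mean zero because $\mathbb E[\bar x_m(t)x_m(t')]$ is real. Therefore
$$\mathbb E|\Xi_{nl}|^2\lesssim R^{-4}\sum_m\frac{\langle m\rangle^{4\varepsilon}}{(N^2+|m|^2)^2}\lessapprox R^{-4}N^{-2}.$$
By hypercontractivity, the block of $M(t)M(t')$ has Hilbert–Schmidt norm $\lessapprox N_1N_2R^{-2}N^{-1}=R^{-1}$. It follows that
$$\Upsilon=\iint\|M(t)M(t')\|_{H^r\to H^r}\,dt\,dt'$$
has finite expectation for $|r|\le\frac12$.

Let $\mathcal Jf=\int_0^tM(t')f(t')\,dt'$. The Volterra operator $\mathcal J^2$ is bounded on $C([-\pi,\pi];H^r)$, and its $j$-th power has norm at most $\Upsilon^j/j!$. Thus
$$f=(1+\mathcal J)(1-\mathcal J^2)^{-1}f_0$$
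solves $f=f_0+\mathcal Jf$, with a loss of only $C\varepsilon$ derivatives. So the equation in the lemma, with forcing in $L^2_tH^r$ and datum in $H^r$, has a solution in $C([-\pi,\pi];H^{r-C\varepsilon})$.

Now let $F\in\mathcal F'$. Define $(w_0)_p=-F_p/\sigma$ for $\sigma\ne0$, and $(w_0)_p=0$ otherwise. By (2.2), $w_0\in\mathcal W\cap C_tH^{-9\delta/2}$. Moreover $\mathcal Lw_0=F-F^0$, where $F^0\in L^2_tH^{-9\delta/2}$ is the part of $F$ on $\sigma=0$. Use the preceding paragraph to solve
$$(\mathcal L-\theta\rho(D)-A)w_1=F^0+(\theta\rho(D)+A)w_0,\qquad w_1(0)=\psi-w_0(0).$$
As $\varepsilon\ll\delta$, both $w_1$ and $\mathcal Lw_1$ belong to $L^2_tH^{-5\delta}$. Hence $\chi w_1\in X^{-5\delta,1}\subset\mathcal W$. Set $\mathcal G(\psi,F)=w_0+\chi w_1$.

Each block above converges as $k\to\infty$, so $A$, $\mathcal J$ and $\mathcal J^2$ converge in probability in the norms just used. The multipliers $\rho(D)$ and $e^{\pm i\omega_n(t)}$ converge in operator norm after a further loss of $C\varepsilon$ derivatives. Continuity of inversion gives the convergence of $\mathcal G$. ∎

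### 4.2. Proof of Theorem 1.1

For finite $k$, let $u_{\rm lin}$ solve (1.3) with $\bar u^2$ deleted. Locally in time, $u_{\rm lin}\in C_tL^2\cap X^{0,b}$ for all $b<\frac12$. Lemma 2.2 and the standard contraction argument [20] give a unique maximal solution $u^{(k)}$ in the class $u_{\rm lin}+X^{0,\frac12+\delta}_{\rm loc}$. This is the solution in Theorem 1.1.

**Step 1: the ansatz.** Let $k$ be finite, and write
$$u=z+Y+v,\qquad v=B(Y+v)+w'.$$
We have $\bar z^2=\mathcal LY+\mathcal R(z,z)$ and $2\bar z\bar f=\mathcal LBf+Sf$. So, on a time interval contained in $(0,1)$, the differential equation in (1.3) is equivalent to
$$\mathcal Lw'=\mathcal R(z,z)+S(Y+v)+(\bar Y+\bar v)^2+\Gamma u+\theta\rho(D)(Y+v).$$
Substituting $Sv=SBY+SBv+Sw'$ and using (2.6), we obtain
$$\mathcal Lw'=f_*+Hv+Av+Sw'+\bar v^2+\theta\rho(D)(Y+v).$$

For a dyadic number $K$, let $B^\sharp=\sum_{R>K}B_R$ and $B^\flat=B-B^\sharp$. Put $w=w'+B^\flat v$. The problem becomes
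$$
v=BY+B^\sharp v+w,\qquad(\mathcal L-\theta\rho(D)-A)w=F(w),\qquad w(0)=\psi(w),\tag{4.1}
$$
where
$$
\begin{aligned}F(w)&=f_*+Hv+S(w-B^\flat v)+\mathcal LB^\flat v+\bar v^2+\theta\rho(D)Y+(\theta\rho(D)+A)(BY+B^\sharp v),\\ \psi(w)&=\phi-(Y+BY+B^\sharp v)(0).\end{aligned}
$$
By Proposition 3.1 and Lemma 4.1, the system (4.1) also makes sense for $k=\infty$.

**Step 2: the fixed point.** Let $k=\infty$. By Proposition 3.1(i), we can choose $K$ so that
$$\|B^\sharp\|_{\mathcal V\to\mathcal V}<\tfrac12,\qquad\|\mathcal G\|\,\|B^\sharp\|_{\mathcal V\to\mathcal C}<\tfrac18.$$
Then $v=(1-B^\sharp)^{-1}(BY+w)$ is an affine function of $w$, with Lipschitz constant at most $2$ from $\mathcal W$ to $\mathcal V$. The map $w\mapsto\mathcal G(\psi(w),0)$ has Lipschitz constant less than $\frac14$ on $\mathcal W$.

The operator $B^\flat$ involves only finitely many frequencies. By Proposition 3.1 and Lemmas 2.2 and 4.1, $F:\mathcal W\to\mathcal F$ is therefore a continuous polynomial map of degree two.

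Let $P_J$ be the projection onto $[p]\le J$, and set
$$\Pi F=(1-P_J)F+\mathbf 1_{[0,T]}(t)P_JF.$$
Then $\Pi F=F$ on $(0,T)$, and
$$\|\Pi\|_{\mathcal F\to\mathcal F'}\lesssim J^{-\delta/2}+T^{1/2}J^C.$$
Consider the ball in $\mathcal W$ of radius $4+4\|\mathcal G(\psi(0),0)\|_{\mathcal W}$. Choose $J$ large and then $T<1$ small, so that $w\mapsto\mathcal G(0,\Pi F(w))$ has size less than $1$ and Lipschitz constant less than $\frac14$ on this ball. Then
$$w\longmapsto\mathcal G\big(\psi(w),\Pi F(w)\big)\tag{4.2}$$
is a contraction of the ball, and its fixed point solves (4.1) on $(0,T)$. We define
$$u=z+Y+BY+B^\sharp v+w.$$
By (2.2), $u-z\in C([0,T];H^{-5\delta})$, and $5\delta=\frac1{20}$.

The numbers $K$, $J$ and $T$ can be chosen dyadic and measurable, in terms of the norms of the objects with $k=\infty$. Thus $T$ and $u$ do not depend on the regularization.

**Step 3: convergence.** The conditions in Step 2 persist under small perturbations of the objects in Proposition 3.1 and Lemma 4.1. With probability tending to one, (4.2) is therefore a contraction for finite $k$, with the same $K,J,T$ and the same ball. Its fixed point depends continuously on these objects. So the resulting functions $\tilde u^{(k)}$ satisfy
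$$\tilde u^{(k)}-z^{(k)}\longrightarrow u-z^{(\infty)}\quad\text{in probability in }C([0,T];H^{-1/20}).$$

It remains to identify $\tilde u^{(k)}$ with $u^{(k)}$. For finite $k$, the fields $z$ and $Y$ have finitely many spatial modes. By Lemma 2.3, (3.3) and (2.2), $\tilde u^{(k)}\in X^{-5\delta,\frac12-4\delta}$. By Step 1, it solves (1.3) on $(0,T)$, with the square defined by Lemma 2.2. That lemma and Duhamel's formula give
$$\tilde u^{(k)}-u_{\rm lin}\in X^{\frac12,\frac12+4\delta}([0,T]).$$
In particular, $\tilde u^{(k)}\in C([0,T];L^2)$. Its square is then the pointwise square, since both are limits of the squares of spatial frequency truncations. By uniqueness, $u^{(k)}$ exists on $[0,T]$ and equals $\tilde u^{(k)}$.

Finally, the modewise convergence in Subsection 2.3 and dominated convergence give $z^{(k)}\to z^{(\infty)}$ in $L^2(\Omega;C([0,1];H^s))$ for $s<-1-\alpha$. This proves Theorem 1.1. ∎

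## References

[1] J. Bourgain, *Invariant measures for the 2D-defocusing nonlinear Schrödinger equation*, Comm. Math. Phys. 176 (1996).

[2] N. Burq, N. Camps, C. Sun, N. Tzvetkov, *Beyond the probabilistic scaling for NLS on the ball*, arXiv:2606.07010.

[3] Y. Deng, A. Nahmod, H. Yue, *Invariant Gibbs measures and global strong solutions for nonlinear Schrödinger equations in dimension two*, Ann. of Math. 200 (2024).

[4] Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).

[5] A. Deya, R. Fukuizumi, L. Thomann, *Renormalization of a 1d quadratic Schrödinger model with additive noise*, arXiv:2304.03114.

[6] A. Deya, N. Schaeffer, L. Thomann, *A nonlinear Schrödinger equation with fractional noise*, arXiv:2005.01370.

[7] J. Forlano, T. Oh, Y. Wang, *Stochastic nonlinear Schrödinger equation with almost space-time white noise*, arXiv:1805.08413.

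[8] A. Grünrock, *Some local wellposedness results for nonlinear Schrödinger equations below $L^2$*, arXiv:math/0011157.

[9] M. Gubinelli, P. Imkeller, N. Perkowski, *Paracontrolled distributions and singular PDEs*, Forum Math. Pi 3 (2015).

[10] M. Gubinelli, H. Koch, T. Oh, *Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity*, J. Eur. Math. Soc. 26 (2024).

[11] S. Janson, *Gaussian Hilbert spaces*, Cambridge University Press, 1997.

[12] C. Kaneshiro, *A new proof of the abstract random tensor estimate by Deng, Nahmod, and Yue*, arXiv:2512.02250.

[13] C. Kenig, G. Ponce, L. Vega, *Quadratic forms for the 1-D semilinear Schrödinger equation*, Trans. Amer. Math. Soc. 348 (1996).

[14] N. Kishimoto, *Low-regularity bilinear estimates for a quadratic nonlinear Schrödinger equation*, J. Differential Equations 247 (2009).

[15] N. Kishimoto, *A remark on norm inflation for nonlinear Schrödinger equations*, Commun. Pure Appl. Anal. 18 (2019).

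[16] R. Liu, *Local well-posedness of the periodic nonlinear Schrödinger equation with a quadratic nonlinearity $\bar u^2$ in negative Sobolev spaces*, arXiv:2210.15066.

[17] R. Liu, *On the probabilistic well-posedness of the two-dimensional periodic nonlinear Schrödinger equation with the quadratic nonlinearity $|u|^2$*, arXiv:2205.07797.

[18] N. Schaeffer, *Multilinear smoothing and local well-posedness of a stochastic quadratic nonlinear Schrödinger equation*, arXiv:2204.02808.

[19] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).

[20] T. Tao, *Nonlinear dispersive equations. Local and global analysis*, CBMS 106, American Mathematical Society, 2006.

[21] J. Tropp, *An introduction to matrix concentration inequalities*, Found. Trends Mach. Learn. 8 (2015).

[22] *Cubic NLS on the circle with white-noise initial data: a strong solution*, preprint, arXiv:2612.12903.
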